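\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[totalwidth=16cm,totalheight=24cm]{geometry}
\usepackage{hyperref}

\newcommand{\HH}{\mathbb H^3}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CC}{\mathcal{CC}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hess}{Hess}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\title[Convex hyperbolic 3-manifolds with mixed boundary data]{Existence and uniqueness of convex hyperbolic 3-manifolds with mixed boundary data}
\author{Claude}
\date{Autonomous unpublished manuscript}

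\begin{document}

\begin{abstract}
Let $M$ be a compact oriented 3-manifold with disconnected, possibly compressible, boundary, whose interior admits a convex cocompact hyperbolic metric. On each boundary component we prescribe one of four objects: a conformal structure at infinity, an induced metric of arbitrary regularity, a smooth third fundamental form, or a bending lamination. We determine exactly which data come from a convex hyperbolic metric, and we show that this metric is unique. (When laminations are prescribed on the whole boundary, the answer is already known.) For $M=S\times[0,1]$ this proves uniqueness in the existence theorems of Mesbah, answering his questions, and extends them to all metrics of curvature at least $-1$ in the sense of Alexandrov. Uniqueness is obtained by counting fixed points on the sphere at infinity.
\end{abstract}

\maketitle

\section*{Introduction}

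Throughout the paper $M$ is a compact, connected, oriented 3-manifold with at least two boundary components, whose interior admits a complete convex cocompact hyperbolic metric. We write $\CC(M)$ for the space of such metrics up to isotopy, and $\ML(\partial M)$ for the space of measured laminations on $\partial M$.

\subsection{Convex cores and convex surfaces}
Let $g\in\CC(M)$, let $N_g$ be the corresponding complete manifold and let $C(g)$ be its convex core. We call $g$ \emph{Fuchsian} if $C(g)$ is two-dimensional. As $\partial M$ is disconnected, this happens only when $M=S\times[0,1]$ and the limit set is a round circle.

Each component $S$ of $\partial M$ is faced by one component of $N_g\setminus C(g)$, called an end. A \emph{convex surface facing $S$} is the boundary of a closed geodesically convex subset of $N_g$ which meets this end in a bounded set and contains all the other ends. It is marked by $S$ through the nearest point projection. We call it \emph{strictly convex} if it is smooth with positive definite second fundamental form.

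The innermost convex surfaces are the components of $\partial C(g)$. They are pleated along the bending lamination $b(g)\in\ML(\partial M)$. By Bonahon and Otal \cite{BO} and Lecuire \cite{Lec}, the bending laminations of non-Fuchsian metrics are exactly the $\lambda$ such that:
\begin{itemize}
\item[(a)] every closed leaf of $\lambda$ has weight less than $\pi$;
\item[(b)] $i(\lambda,\partial E)>2\pi$ for every essential disc $E\subset M$;
\item[(c)] there is $\eta>0$ such that $i(\lambda,\partial E)\geq\eta$ for every essential annulus $E\subset M$.
\end{itemize}

\subsection{Four types of boundary data}
Give each component $S$ of $\partial M$ one of the types C, I, III, L, and let $\partial_LM$ be the union of the components of type L. \emph{Boundary data} consist of a conformal structure on each component of type C, a length metric on each component of type I, a smooth Riemannian metric on each component of type III, and a measured lamination $\mu$ on $\partial_LM$.

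A \emph{realization} of the data is a metric $g\in\CC(M)$, together with a convex surface $\Sigma_S$ facing each $S$ of type I or III, such that, up to isotopy:
\begin{itemize}
\item in type C, the datum is the conformal structure at infinity;
\item in type I, it is the path metric induced on $\Sigma_S$;
\item in type III, $\Sigma_S$ is strictly convex and the datum is its third fundamental form;
\item the restriction of $b(g)$ to $\partial_LM$ is $\mu$.
\end{itemize}
Cutting $N_g$ along the $\Sigma_S$, and along the components of $\partial C(g)$ of type L, gives a convex hyperbolic manifold with these data on its boundary. When $g$ is Fuchsian it may reduce to a totally geodesic surface.

We call the data \emph{admissible} if the following three conditions hold.
\begin{itemize}
\item Each metric of type I induces the topology of the surface and has curvature $\geq-1$ in the sense of Alexandrov.
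\item Each metric of type III has curvature $<1$, and those of its closed geodesics which are contractible in $M$ have length $>2\pi$.
\item Either $\mu$ extends to a lamination on $\partial M$ satisfying (a), (b), (c), or $M=S\times[0,1]$ and $\mu=0$.
\end{itemize}
The last condition is topological. If $M$ is a product or is acylindrical, it only says that the closed leaves of $\mu$ have weight less than $\pi$ (Lemma \ref{explicit}).

\subsection{Earlier work}
For data of a single type, the conformal case is the Ahlfors--Bers theorem. Smooth metrics of curvature $>-1$ were realized by Labourie \cite{Lab3}. Schlenker \cite{Sch2} proved uniqueness for them and solved the problem for third fundamental forms. Slutskiy \cite{Slu} realized Alexandrov metrics when $M$ is a product. Prosanov proved uniqueness for general convex boundaries in Fuchsian manifolds \cite{Pro1} and for a class of polyhedral boundaries \cite{Pro2}. Dular and Schlenker proved Thurston's conjectures that $g$ is determined by $b(g)$ when it is not Fuchsian \cite{DS1}, and by the induced metric on $\partial C(g)$ \cite{DS2}. Dular \cite{Dul} extended the first of these results to geometrically finite manifolds.

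For mixed data, Chen and Schlenker \cite{CS} proved existence and uniqueness when $\partial M$ is incompressible, no component has type L, and the metrics of type I are smooth with curvature $>-1$. Laminations were included by Mesbah \cite{Mes} for $M=S\times[0,1]$. His Theorems A and A* realize a lamination on one side together with a smooth metric of curvature $>-1$, or a third fundamental form, on the other. His Theorem C, first obtained by Lecuire in unpublished notes, does the same for a hyperbolic metric on the boundary of the convex core or a conformal structure. Mesbah asks in each case whether the solution is unique, and he proves this for a hyperbolic metric and a small lamination.

\subsection{Main theorems}
From now on we assume that $\partial_LM\neq\partial M$, since the remaining case is settled by \cite{BO,Lec,DS1}.

\begin{thmA}
Boundary data on $M$ have a realization if and only if they are admissible, and the realization is then unique up to isotopy. If a metric of type I is smooth with curvature $>-1$, the surface realizing it is smooth and strictly convex.
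\end{thmA}

For products this reads as follows.

\begin{thmB}
Let $S$ be a closed oriented surface of genus at least two, and let $\mu\in\ML(S)$ have no closed leaf of weight $\geq\pi$. Choose on $S$ one of the following:
\begin{enumerate}
\item a metric $h$ of curvature $\geq-1$ in the sense of Alexandrov;
\item a smooth metric $h^*$ of curvature $<1$ whose contractible closed geodesics are longer than $2\pi$;
\item a conformal structure $c$.
\end{enumerate}
There is exactly one quasi-Fuchsian manifold with upper bending lamination $\mu$ which has on its lower side, respectively, a convex surface with induced metric $h$, a strictly convex surface with third fundamental form $h^*$, or the conformal structure $c$ at infinity. In the first two cases the surface is unique as well.
\end{thmB}

This answers the three questions in the introduction of \cite{Mes} affirmatively. We prove uniqueness in the following stronger form, which is also used to prove existence.

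\begin{thmC}
Consider two realizations $(g,(\Sigma_S))$ and $(g',(\Sigma'_S))$ of the same data. For each $S$ not of type L, let $f_S$ be a map compatible with the markings, which is a conformal map between the surfaces at infinity in type C, and an isometry $\Sigma_S\to\Sigma_S'$ for the induced metrics in type I and for the third fundamental forms in type III. Then all the $f_S$ are induced by one isometry $N_g\to N_{g'}$, which is isotopic to the identity.
\end{thmC}

To prove Theorem C we place the two universal covers in $\HH$ in an arbitrary relative position. A point $x$ of a lifted surface is a \emph{contact} if, roughly, $f(x)$ lies on an outer normal ray at $x$, or the other way round. Projection onto a convex set contracts lengths, so a contact is a fixed point of index one. Since $\chi(\Sp)=2$, there are at most two contacts. On the other hand, the dynamics of the group produces a position with three contacts unless $f$ is a congruence.

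The plan of bounding fixed points by an index and then creating too many of them comes from the work of He and Schramm on circle domains \cite{HS}. Counting zeros is also classical in the infinitesimal rigidity of ovaloids \cite{Vek}. For laminations we rely on the bending theorem and on the approximation by $k$-surfaces of \cite{DS1}. The analytic part of the existence proof follows \cite{Lab1,Lab3,Sch1,Sch2}, and the passage to Alexandrov metrics follows \cite{Slu}. We do not treat cusps, or non-smooth dual metrics other than laminations.

\subsection*{Outline of the paper}
Section 1 collects background. Section 2 proves a closing lemma. In Section 3 we bound the number of contacts, and in Section 4 we deduce Theorem C. Theorems A and B are proved in Section 5.

\section{Preliminaries}

\subsection{Convex surfaces and their duals}\label{dual}
See \cite[Chapter II.1]{CEM} and \cite[Section 1]{Sch2} for details. Write $N_g=\HH/\Gamma$, let $\Lambda\subset\Sp$ be the limit set, and let $\Omega$ be a component of $\Sp\setminus\Lambda$ lying over $S$. We give $\Omega$ the type of $S$. A convex surface $\Sigma$ facing $S$ has a lift $\Sigma_\Omega$ facing $\Omega$. This lift bounds a closed convex set $K$ with nonempty interior and with ideal boundary $\Sp\setminus\Omega$. The stabilizer of $\Omega$ acts cocompactly on $\Omega$ and on $\Sigma_\Omega$.

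Let $p:\HH\cup\Omega\to K$ be the nearest point projection. It multiplies the length of a path at distance $\geq t$ from $K$ by at most $1/\cosh t$. The \emph{rays issued from} $x\in\Sigma_\Omega$ are the open geodesic rays from $x$ to the points $z\in\Omega$ with $p(z)=x$.

We regard de Sitter space $dS^3$ as the space of open round discs of $\Sp$, or equivalently of half-spaces of $\HH$. On the discs of $\C$ with centre $c$ and radius $R$, its metric is
\begin{equation}\label{dS}
(|dc|^2-dR^2)/R^2 .
\end{equation}
Suppose that $\Sigma$ is strictly convex. For $z\in\Omega$ let $D(z)\ni z$ be the disc bounding the outer half-space tangent to $K$ at $p(z)$. Then $D$ is a diffeomorphism from $\Omega$ onto a spacelike surface $\Sigma^*_\Omega\subset dS^3$, whose induced metric is the third fundamental form. Two distinct discs of $\Sigma^*_\Omega$ are never nested.

A strictly convex surface is disjoint from the convex core, so $K$ contains a uniform neighbourhood of the convex hull of $\Sp\setminus\Omega$. A disc whose half-space misses the interior of $K$ therefore has its closure in $\Omega$. Consequently:
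\begin{itemize}
\item[(H)] a continuous, strictly increasing path of discs which starts inside a disc of $\Sigma_\Omega^*$, and whose half-spaces exhaust $\HH$, meets $\Sigma^*_\Omega$ exactly once.
\end{itemize}

\subsection{Bending laminations and $k$-surfaces}
\begin{theorem}[\cite{KS,BO,Lec,DS1}]\label{bend}
The map $b:\CC(M)\to\ML(\partial M)$ is continuous. It restricts to a homeomorphism from the non-Fuchsian metrics onto the set of laminations satisfying (a), (b), (c), and this set is open.
\end{theorem}

For $k\in(-1,0)$, each end contains a unique strictly convex surface of constant curvature $k$, called its $k$-surface \cite{Lab2}. Let $\psi_k(g)$ be the isotopy class of the third fundamental forms of these surfaces. It is a metric of curvature $k/(1+k)$ on $\partial M$, and it depends continuously on $g$.

\begin{theorem}[{\cite[Sections 2.4 and 4.1]{DS1}}]\label{approx}
There are homeomorphisms $u_k$, defined separately on each component of $\partial M$, from the space of isotopy classes of metrics of curvature $k/(1+k)$ onto $\ML(\partial M)$, such that $u_k\circ\psi_k\to b$ uniformly on compact sets as $k\to-1$.
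\end{theorem}

Let $Y_\mu\subset\CC(M)$ be the set of $g$ such that $b(g)$ restricts to $\mu$ on $\partial_LM$. By Theorem \ref{bend} it is closed, and it is nonempty exactly when $\mu$ is admissible. It is then a topological manifold, and
\begin{equation}\label{dim}
\dim Y_\mu=\sum_{S\not\subset\partial_LM}m_S,\qquad m_S=6\,\mathrm{genus}(S)-6 .
\end{equation}
Indeed, if $\partial_LM$ is empty then $Y_\mu=\CC(M)$. If $\partial_LM$ is one side of a product and $\mu=0$, then $Y_\mu$ is the Fuchsian locus. In all other cases $b$ identifies $Y_\mu$ with an open subset of $\ML(\partial M\setminus\partial_LM)$.

\begin{lemma}\label{explicit}
If $\partial M$ is incompressible, then $\mu$ is admissible if and only if it satisfies (a), and satisfies (c) for the annuli with boundary in $\partial_LM$.
\end{lemma}
\begin{proof}
Necessity is clear. If $M$ is a product and $\mu\neq0$, complete $\mu$ by a small multiple of a lamination which fills the surface together with $\mu$. Suppose that $M$ is not a product, and let $S\not\subset\partial_LM$. The characteristic submanifold does not contain all of $S$. Hence there is an essential simple closed curve $c\subset S$ such that $i(c,\alpha)=0$ for every boundary curve $\alpha\subset S$ of an essential annulus. Put a minimal filling lamination $\nu$ on $S$. Then $i(\nu,\cdot)$ is positive on the projectively compact set of nonzero laminations having zero intersection with $c$. So $i(\nu,\alpha)$ is bounded below, and (c) holds for the extension.
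\end{proof}

\subsection{Limits of immersions}
\begin{theorem}\label{imm}
Let $j_n$ be smooth immersions of an open disc into $\HH$, or spacelike immersions into $dS^3$. Assume that the induced metrics converge smoothly to a metric $h$, and that the determinants of the shape operators are bounded below by a positive constant.
\begin{enumerate}
\item \emph{(Labourie \cite[Th\'eor\`eme D]{Lab1}.)} In $\HH$, if the $j_n$ converge uniformly and the integrals of their mean curvatures are bounded, then a subsequence converges smoothly.
\item \emph{(Schlenker \cite[Th\'eor\`eme 5.6]{Sch1}; see also \cite{BBZ}.)} In $dS^3$, suppose that the $1$-jets at a point $x$ converge, and that no subsequence converges smoothly near $x$. Then there is a maximal geodesic of $h$ on which a subsequence converges to an isometric parametrization of a geodesic of $dS^3$.
\end{enumerate}
\end{theorem}
The integral bound in (1) holds for embeddings of bounded diameter into boundaries of convex sets \cite[Lemma 3.7]{BDMS}.

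\subsection{The coincidence index}
Let $U\subset\Sp$ be open, and let $u,v:U\to\Sp$ be continuous maps such that $\{u=v\}$ is compact. Their coincidence index $I(u,v;U)$ is the local degree of $u-v$ in charts. It is additive and symmetric in $u,v$. It is invariant under orientation-preserving homeomorphisms of the source and of the target, and under homotopies whose coincidences stay in a compact set. Lefschetz's formula gives $I(u,v;\Sp)=\deg u+\deg v$. See \cite{Vic}.

The fixed point index is $\ind(v,U)=I(\id,v;U)$. It takes the same value for $v_1\circ v_2$ and $v_2\circ v_1$ at corresponding fixed points \cite{GD}. A fixed point near which a map of a surface is a strict contraction, for a length metric, is isolated and has index $1$. Indeed, the map sends a small ball compactly into itself and has a null-homotopic iterate there, so its Lefschetz number on that ball is $1$.

Let $\phi$ be an orientation-preserving homeomorphism of $\Sp$ with no fixed point on $\partial U$. If $u,v:\Sp\to\Sp$ are continuous, with $u=\id$ and $v=\phi$ outside $U$, additivity gives
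\begin{equation}\label{lef}
I(u,v;U)=\ind(\phi,U)+\deg u+\deg v-2 .
\end{equation}
In particular, $\ind(\phi,U)$ is unchanged if $\phi$ is modified inside $U$ to another orientation-preserving homeomorphism.

\section{Closing lemma}

The following lemma extends the closing lemma of \cite{Mes} to all $M$. We prove it by reduction to Theorem \ref{bend}.

\begin{lemma}\label{closing}
Let $g_n\in Y_\mu$. Assume that, for each $S\not\subset\partial_LM$, the induced metric on the component of $\partial C(g_n)$ facing $S$ stays in a compact subset of Teichm\"uller space. Then a subsequence of $(g_n)$ converges in $Y_\mu$.
\end{lemma}

\begin{proof}
We may assume that no $g_n$ is Fuchsian. Let $\Gamma_n$ be the holonomy group and let $C_n\subset\HH$ be the convex hull of its limit set. Call a component of $\partial C_n$ \emph{controlled} if it is not of type L. The quotients of these components have diameter at most some $d$ and injectivity radius at least some $\varepsilon>0$. Let $a_n$ be the infimum, over the points $x$ of controlled components, of the inradius of $C_n\cap B(x,1)$. After extraction, either $a_n\to0$ or $a_n$ is bounded below.

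\smallskip
\emph{Case 1: $a_n\to0$.} Normalize so that the inradius tends to $0$ at a fixed point $o$, lying on a controlled component $P_n$. After extraction $C_n$ converges to a closed convex subset $C_\infty$ of a plane $\Pi$. Fix $R>2d+2$.

If $C_\infty\neq\Pi$, then $\HH\setminus C_\infty$ is connected. Push two points of $\partial C_n\cap B(o,R)$ a distance $1$ along outer normals. For large $n$ the resulting points can be joined outside $C_n$, and this path projects to $\partial C_n$. Thus $\partial C_n\cap B(o,R)\subset P_n$. If $C_\infty=\Pi$, then $\partial C_n\cap B(o,R)$ lies in two Lipschitz graphs over a disc of $\Pi$, both converging to that disc, and one of them lies in $P_n$.

In both situations $C_n\cap B(o,R)$ is within distance $o(1)$ of $P_n$. Translating by the stabilizer of $P_n$, we see that every point of $C_n$ within distance $1$ of $P_n$ is within $o(1)$ of it. By connectedness this holds for all of $C_n$. So every component of $\partial C_n$ has a translate under this stabilizer which meets $B(o,d+1)$.

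Since $\partial M$ is disconnected, it follows that $C_\infty=\Pi$, and that the second graph lies in a component $Q_n$ covering another component of $\partial M$. The stabilizer of $P_n$ is generated by elements moving $o$ by at most $2d+1$, and these must preserve $Q_n$. Hence $\partial C_n=P_n\cup Q_n$, with both components invariant under $\Gamma_n$. Thus $\Gamma_n$ is quasi-Fuchsian and $M=S\times[0,1]$.

A fixed loop of $S$ lifts to a path of bounded length in $P_n$ from $o$ to some $\gamma_no$. Take $y_n\in Q_n$ tending to $o$. The description by graphs, for a larger $R$, gives a path of bounded length in $Q_n$ from $y_n$ to $\gamma_ny_n$. So both boundary metrics of $C(g_n)$ stay in a compact set. By the theorem of Sullivan and Epstein--Marden \cite[Chapter II.2]{CEM} so do both conformal structures at infinity, and Bers's theorem gives a convergent subsequence.

\smallskip
\emph{Case 2: $a_n$ is bounded below.} Radial projection from the centres of the inscribed balls gives $a\in(0,\varepsilon)$ with the following property. If $x$ lies on a controlled component $P$, then $\partial C_n\cap B(x,a)\subset P$, the intrinsic and ambient distances are uniformly comparable on this set, and any two support planes at its points meet with exterior angle at most $\pi-a$.

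By \cite[Sections II.1.10--11]{CEM}, geodesic arcs of length $a$ in $P$ then have bending at most $\pi-a$. So, after extraction, $b(g_n)$ converges to a lamination $\lambda$ which extends $\mu$ and satisfies (a). By Theorem \ref{bend} it suffices to check (b) and (c) for $\lambda$. As $\mu$ is admissible, we need only consider discs and annuli with a boundary curve outside $\partial_LM$. We use the fact that the total curvature in $\HH$ of a geodesic arc of $\partial C_n$ is at most its bending measure.

Let $E$ be such a disc. The geodesic representative of $\partial E$ lifts to a closed curve of bounded length in a controlled component. These curves are locally bi-Lipschitz in $\HH$, uniformly in $n$. Up to isometries they subconverge to a closed, locally injective curve, which cannot lie in a geodesic. They therefore have inscribed triangles converging to a triangle of positive area $\theta$. Total curvature is at least the sum of the exterior angles of an inscribed triangle, so $i(\lambda,\partial E)\geq2\pi+\theta$. This proves (b).

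Suppose that (c) fails. After a diagonal extraction there are essential annuli $E_n$ with $i(b(g_n),\partial E_n)\to0$. Let $\alpha_n,\beta_n$ be the geodesic representatives in $\partial C(g_n)$ of their boundary curves, with $\alpha_n$ not of type L. The annulus gives lifts $\tilde\alpha_n,\tilde\beta_n\subset\partial C_n$ invariant under the same element $\gamma_n\neq1$.

As $\alpha_n$ has length at least $\varepsilon$, the unit subarcs of $\tilde\alpha_n$ have total curvature $o(1)$. So $\tilde\alpha_n$ is $(1+o(1))$-bi-Lipschitz and lies within $o(1)$ of the axis of $\gamma_n$ \cite[Section I.4.2]{CEM}. The translation length of $\gamma_n$, and hence the length of $\beta_n$, is then at least $\varepsilon/2$. The same argument now applies to $\tilde\beta_n$.

By the choice of $a$, the curves $\tilde\alpha_n$ and $\tilde\beta_n$ lie in the same controlled component and stay at intrinsic distance $o(1)$ from each other. They are complete geodesics of a hyperbolic surface of injectivity radius at least $\varepsilon$, so they coincide. The lifted annulus can then be pushed equivariantly into $\tilde\alpha_n$. So $E_n$ is homotopic into $\partial M$ relative to its boundary, a contradiction.
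\end{proof}

\section{Counting contacts}

In Sections 3 and 4 we are in the setting of Theorem C, and primes refer to the second realization. For a component $\Omega$ of type C, I or III, let $X_\Omega$ be $\Omega$, $\Sigma_\Omega$ or $\Sigma_\Omega^*$ respectively. Let $X$ be the disjoint union of the $X_\Omega$; it is nonempty. The maps $f_S$ lift to a homeomorphism $f:X\to X'$ which is equivariant for the isomorphism $\gamma\mapsto\gamma'$ given by the markings.

By Marden's isomorphism theorem \cite[Theorem 8.1]{Mar}, the markings are induced by an equivariant, orientation-preserving quasiconformal homeomorphism $\phi$ of $\Sp$. We choose it so that $\phi=f$ in type C and $D'\circ\phi=f\circ D$ in type III.

By cocompactness, when $z\in\Omega$ tends to $\xi\in\partial\Omega$, the point $p(z)$ and the disc $D(z)$ tend to $\xi$. When $x\in X_\Omega$ tends to $\xi$, its image $f(x)$ tends to $\phi(\xi)$.

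\subsection{Rays in de Sitter space}
We first need a substitute for normal rays in type III. The monotonicity in (2) below is a general feature of convex foliations of spacetimes; compare \cite{Bel}.

\begin{lemma}\label{flow}
Let $\Sigma$ be strictly convex and let $\zeta\in\Lambda$. There is a smooth family of timelike curves $(x(\tau))_{\tau\geq0}$, with $x(0)=x\in\Sigma_\Omega^*$, which is natural under isometries, depends continuously on $\zeta$, and satisfies the following.
\begin{enumerate}
\item For $\tau_1<\tau_2$ the closure of $x(\tau_1)$ lies in $x(\tau_2)$, and these discs exhaust $\Sp\setminus\{\zeta\}$.
\item If $\tau$ is a smooth positive function on an open subset of $\Sigma^*_\Omega$, then $x\mapsto x(\tau(x))$ strictly decreases the squared norm of every nonzero tangent vector.
\end{enumerate}
\end{lemma}
\begin{proof}
Use the upper half-space model with $\zeta=\infty$. Let $r(c)$ be the Euclidean distance from $c\in\C$ to $K$. Then $r$ vanishes outside $\Omega$, and $\Sigma_\Omega^*$ is the smooth graph $R=r(c)$ over $\Omega$. We have
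$$|c|^2-r(c)^2=\sup_{(w,t)\in K}\big(2\,c\cdot w-|w|^2-t^2\big).$$
This function is convex. Its gradient is $2w(c)$, where $w(c)$ is the horizontal coordinate of the point of tangency. The surface $\Sigma_\Omega$ is tangent to hemispheres, so it is nowhere vertical and $w$ is a local diffeomorphism. Hence $\Hess(|c|^2-r^2)>0$ on $\Omega$.

The number $|\nabla r|$ is the sine of the angle, at the point of tangency, between the inner normal and the direction of $\zeta$. This angle is a continuous function on $\Sigma_\Omega\times\Lambda$, is less than $\pi/2$, and is invariant under a cocompact group. So $r$ is $\kappa$-Lipschitz for some $\kappa<1$.

Let $x(\tau)$ be the flow of the vector field $V$ given by
$$\dot c=r\nabla r(c),\qquad\dot R=R .$$
Along the flow $r(c)$ is nondecreasing and $r(c)\leq R$. So $c$ stays in $\Omega$ and $|\dot c|\leq\kappa\dot R$, which proves (1).

By \eqref{dS}, the Lie derivative of the metric along $V$ is
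$$-R^{-2}\Hess(|c|^2-r^2)(dc,dc).$$
The function $\sigma=R^2-r(c)^2$ vanishes on $\Sigma^*_\Omega$ and satisfies $d\sigma=-2R^2\langle V,\cdot\rangle$. So the flow of $V/d\sigma(V)$ permutes the level surfaces of $\sigma$, is orthogonal to them, and strictly shortens their tangent vectors. Letting the flow time depend on the point adds a multiple of the timelike normal $V$ to the image vector. This can only decrease its squared norm further, which proves (2).
\end{proof}

Fix \emph{centres} $\zeta\in\Lambda$ and $\zeta'\in\Lambda'$. The \emph{ray issued from} a point $x$ of type III is $\{x(\tau):\tau>0\}$, and similarly in $X'$.

\begin{definition}
A point $x\in X$ is a \emph{contact} of $A\in PSL_2(\C)$ in either of the following cases:
\begin{itemize}
\item $x$ has type C and is an attracting or repelling fixed point of $Af$;
\item $x$ has type I or III, and either $Af(x)$ lies on a ray issued from $x$, or $A^{-1}x$ lies on a ray issued from $f(x)$.
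\end{itemize}
\end{definition}

\begin{proposition}\label{two}
Contacts are stable: if $x$ is a contact for $(A,\zeta,\zeta')$, then every sufficiently close triple has a contact close to $x$. Moreover, every $A$ has at most two contacts.
\end{proposition}

The rest of this section proves the proposition. When $A$ is fixed, we replace the primed objects by their images under $A$, and so assume that $A=\id$. The two alternatives in the definition are exchanged by swapping the two realizations.

\subsection{Stability and general position}\label{stab}
In type I, suppose that $f(x)$ lies on a ray issued from $x$. Then $x$ is fixed by $p\circ f$. This map is a strict contraction of $\Sigma_\Omega$ near $x$, because $f$ preserves lengths and $f(x)\notin K$.

In type III, suppose that $f(x)$ is contained in a disc of $\Sigma^*_\Omega$. By (H) the curve $\tau\mapsto f(x)(\tau)$ meets $\Sigma_\Omega^*$ at a unique point $T(x)$. By transversality, $T$ is smooth and depends continuously on $A$ and $\zeta'$. If $x$ lies on the ray issued from $f(x)$, then $T$ is defined near $x$ and fixes $x$. It is a strict contraction there by Lemma \ref{flow}(2).

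So each contact is an attracting fixed point of a map which depends continuously on the parameters. This fixed point is isolated, has index $1$, and persists under perturbation. This proves stability.

Call $A$ \emph{generic} if $A\phi$ has no fixed point on $\Lambda$, and $Af(x)\neq x$ for all $x$ of type I or III.

\begin{lemma}\label{generic}
Generic elements are dense in $PSL_2(\C)$.
\end{lemma}
\begin{proof}
The first condition is open. Given $A$, choose a chart in which $\infty\notin\Lambda\cup A\Lambda'$. Near $\Lambda$, the map $F(z)=z-A\phi(z)$ belongs to $W^{1,q}$ for some $q>2$, so it sends null sets to null sets \cite{AIM}. By Ahlfors's theorem $\Lambda$ has zero area. Hence there are arbitrarily small $w\notin F(\Lambda)$, and $A\phi+w$ has no fixed point on $\Lambda$. So the first condition is also dense.

The elements violating the second condition form a union of cosets of three-dimensional stabilizers, parametrized in a locally Lipschitz way by countably many surfaces. This set has measure zero in the six-dimensional group.
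\end{proof}

\subsection{The index of a component}
Assume now that $A=\id$ is generic, and put $\Omega'=\phi(\Omega)$. If $\Omega$ has type C, then $\phi$ is holomorphic on $\Omega$ and is not the identity. Its fixed points have positive index, so $\ind(\phi,\Omega)$ is at least the number of contacts in $\Omega$. We prove the same for types I and III.

\begin{lemma}\label{typeI}
If $\Omega$ has type I, then $\ind(\phi,\Omega)$ is at least the number of contacts in $\Sigma_\Omega$.
\end{lemma}
\begin{proof}
For $x\in\Sigma_\Omega$, let $e^-(x)$ and $e^+(x)$ be the initial and final endpoints of the complete geodesic passing through $x$ and then through $f(x)$. As $x\to\xi\in\partial\Omega$ they tend to $\xi$ and $\phi(\xi)$, because $\phi(\xi)\neq\xi$. On $\Omega$ define
$$u^+=e^+\circ p,\qquad u^-=e^-\circ p,\qquad v=e^-\circ f^{-1}\circ p'\circ\phi .$$
Extend $u^+$ by $\phi$, and extend $u^-$ and $v$ by the identity. We obtain continuous maps of $\Sp$. The maps $p$ and $f^{-1}\circ p'\circ\phi$ from $\Omega$ to $\Sigma_\Omega$ are equivariantly homotopic. The tracks of the homotopy have bounded diameter, so $\deg v=\deg u^-$. Put $n_1=I(\id,u^+;\Omega)$ and $n_2=I(v,\phi;\Omega)$. Since $u^-\neq u^+$ on $\Omega$, formula \eqref{lef} gives
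\begin{align*}
n_1&=\ind(\phi,\Omega)+\deg u^+-1,\\
n_2&=\ind(\phi,\Omega)+\deg u^--1,\\
0&=\ind(\phi,\Omega)+\deg u^++\deg u^--2 .
\end{align*}
Therefore $\ind(\phi,\Omega)=n_1+n_2$.

The fixed points $z_0$ of $u^+$ in $\Omega$ correspond bijectively to the points $x_0=p(z_0)$ such that $f(x_0)$ lies on a ray issued from $x_0$. We claim that each has index $1$.

For $z$ near $z_0$ put $x=p(z)$, $y=f(x)\notin K$ and $\hat x=p(y)$. Let $x_t$ run along the segment from $x$ to $\hat x$, and let $u_t(z)$ be the endpoint of the geodesic ray from $x_t$ through $y$. Suppose that $u_t(z)=z$ and $\hat x\neq x$. Let $s$ be the orthogonal projection to the line through $x$ and $\hat x$, oriented from $x$ to $\hat x$. As $[x,\hat x]\subset K$, we have $s(z)\leq s(x)$ and $s(y)\geq s(\hat x)$. The half-space $\{s\leq s(x_t)\}$ contains the ray from $x_t$ to $z$, and hence contains $y$. So $x_t=\hat x$. The ray is then normal at $\hat x$, which gives $p(z)=\hat x$, a contradiction.

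Thus all the $u_t$ have the same fixed points near $z_0$. Now $u_0=u^+$ and $u_1=G\circ f\circ p$, where $G(y)$ is the endpoint of the normal ray through $y$. The index of $u_1$ at $z_0$ equals that of $p\circ G\circ f=p\circ f$ at $x_0$. This is $1$ by Section \ref{stab}, which proves the claim.

So $n_1$ counts the contacts satisfying the first alternative. After the change of variable $\phi$, the number $n_2$ becomes $n_1$ for the swapped realizations. It therefore counts the contacts satisfying the second alternative.
\end{proof}

\begin{lemma}\label{typeIII}
If $\Omega$ has type III, then $\ind(\phi,\Omega)$ is the number of contacts in $\Sigma^*_\Omega$.
\end{lemma}
\begin{proof}
Let $m:dS^3\to\Sp$ send a disc to its spherical centre, and put $E(z)=f(D(z))$, so that $\phi(z)\in E(z)$. Move $z$ to $mD(z)$ inside $D(z)$, and $\phi(z)$ to $mE(z)$ inside $E(z)$. Near $\partial\Omega$ these two discs are small and disjoint. Hence
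$$\ind(\phi,\Omega)=I(mD,mE;\Omega).$$
The map $mD:\Omega\to\Omega$ is injective, since concentric discs are nested. Extended by the identity, it is a homeomorphism of $\Sp$ homotopic to the identity.

Consider the disjoint open sets
$$W_+=\{z:\overline{E(z)}\subset D(z)\},\qquad W_-=\{z:\overline{D(z)}\subset E(z)\}.$$
They are relatively compact in $\Omega$. They contain all the coincidences of $mD$ and $mE$, because $D(z)\neq E(z)$.

For $z\in\overline{W_+}$, let $E_t(z)$, $0\leq t\leq1$, run along the curve of Lemma \ref{flow} from $E(z)$ to $T(D(z))$. Suppose that $E_t(z)$ and $D(z)$ are concentric. We cannot have $D(z)\subsetneq E_t(z)\subset T(D(z))$, since discs of $\Sigma_\Omega^*$ are not nested. So $E(z)\subset E_t(z)\subset D(z)$. If $E_t(z)\neq E(z)$, then $z\in W_+$ by Lemma \ref{flow}(1). Otherwise $E(z)$ and $D(z)$ are concentric and distinct, and again $z\in W_+$. There are thus no coincidences on $\partial W_+$, and
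$$I(mD,mE;W_+)=I(mD,mTD;W_+)=\ind(T,D(W_+)).$$
The fixed points of $T$ in $D(W_+)$ are exactly the $x$ lying on the ray issued from $f(x)$, and each has index $1$. The set $W_-$ is treated by swapping the two realizations.
\end{proof}

\begin{lemma}\label{typeL}
If $\Omega$ has type L, then $\ind(\phi,\Omega)\geq0$.
\end{lemma}
\begin{proof}
Suppose that one of $g,g'$ is Fuchsian. Then $M$ is a product and $\mu=0$, so both are Fuchsian and $\Omega,\Omega'$ are round discs. If their closures cover $\Sp$, then $\phi$ has no fixed point outside $\Omega$, and the index is $2$. Otherwise they are bounded discs in some chart. We then use the fact that a fixed point free, orientation-preserving homeomorphism between two circles of the plane has nonnegative index \cite[Lemma 2.2]{HS}.

Suppose that neither is Fuchsian. Near $g$, the map $b$ is a homeomorphism onto an open set and is the uniform limit of the maps $u_k\circ\psi_k$. By degree theory there are $g_k\to g$, as $k\to-1$, with $u_k\psi_k(g_k)=b(g)$. Likewise there are $g'_k\to g'$ with $u_k\psi_k(g_k')=b(g')$. As $b(g)$ and $b(g')$ agree on $\partial_LM$, the $k$-surfaces of $g_k$ and $g'_k$ facing $\partial_LM$ have the same third fundamental form.

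Let $\chi_k$ and $\chi'_k$ be quasiconformal maps deforming $g$ to $g_k$ and $g'$ to $g_k'$, and converging uniformly to the identity. Put $\phi_k=\chi'_k\phi\chi_k^{-1}$. For $k$ near $-1$ this map has no fixed point on $\chi_k(\Lambda)$, and
$$\ind(\phi_k,\chi_k\Omega)=\ind(\chi_k^{-1}\chi_k'\phi,\Omega)=\ind(\phi,\Omega).$$
By \eqref{lef}, we may replace $\phi_k$ on $\chi_k\Omega$ by the map induced by the isometry of third fundamental forms. Composing with a M\"obius map close to the identity, we may also assume that this isometry fixes no disc. The proof of Lemma \ref{typeIII} involves only one component, so it applies here and shows that the index is nonnegative.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{two}]
By stability and Lemma \ref{generic}, it suffices to treat a generic $A$. The fixed points of $A\phi$ then form a compact subset of $\Sp\setminus\Lambda$, which meets finitely many components. So $\sum_\Omega\ind(A\phi,\Omega)=2$. Every term is nonnegative, and is at least the number of contacts in the corresponding component.
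\end{proof}

\section{Uniqueness}

Let $\xi$ be the repelling fixed point of an element $\gamma\neq1$ of $\Gamma$. Choose upper half-space coordinates for each realization so that
$$\gamma(z)=\lambda z,\qquad\gamma'(z)=\lambda'z,\qquad|\lambda|,|\lambda'|<1 .$$
Thus $\xi=\infty$ and $\phi(\xi)=\infty$. The \emph{height} of a point of $\HH$ is its Euclidean height, and the height of a disc is its radius. For $x\in X$ of type I or III, let $\rho_\xi(x)$ be the height of $f(x)$ divided by that of $x$. For $x$ of type C, let $\rho_\xi(x)=|df/dz|(x)$.

\begin{lemma}\label{const}
The function $\rho_\xi$ is constant on $X$.
\end{lemma}
\begin{proof}
Choose $\beta_1,\beta_2,\beta_3\in\Gamma$ such that the points $\beta_j(0)$ are distinct. Choose a centre $\zeta\in\Lambda$ different from these points, and put $\zeta'=\phi(\zeta)$. Given $w_1,w_2,w_3\in\C$, let $A_n$ be the M\"obius map with
$$A_n(\beta_j'(0))=\beta_j(\lambda^nw_j),\qquad j=1,2,3.$$
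It is defined for large $n$, and it converges to a limit independent of the $w_j$. The map $\beta_j^{-1}A_n\beta'_j$ sends $0$ to $\lambda^nw_j$. So $A_{n,j}=(\beta_j\gamma^n)^{-1}A_n\,\beta'_j\gamma'^n$ has the form
\begin{equation}\label{blow}
A_{n,j}(z)=w_j+\Big(\frac{\lambda'}{\lambda}\Big)^n\frac{a_{n,j}\,z}{1+e_{n,j}\lambda'^nz},
\end{equation}
where $e_{n,j}$ is bounded and $a_{n,j}$ tends to some $a_j\neq0$ independent of $w_1,w_2,w_3$.

We consider contacts of $A_{n,j}$ with respect to the centres $(\beta_j\gamma^n)^{-1}\zeta$ and $(\beta'_j\gamma'^n)^{-1}\zeta'$, which tend to $\infty$. If $x$ is such a contact, then $\beta_j\gamma^nx$ is a contact of $A_n$ for the centres $\zeta,\zeta'$. It tends to $\beta_j(0)$ if $x$ stays in a compact subset of $X$. So Proposition \ref{two} gives:
\begin{itemize}
\item[$(*)$] for large $n$, the three maps $A_{n,j}$ cannot all have a contact in a given compact subset of $X$.
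\end{itemize}

\emph{Step 1: $|\lambda|=|\lambda'|$.} If not, we may assume by symmetry that $|\lambda'|<|\lambda|$. Take all the $w_j$ equal to one point $w$ of a component $\Omega$ not of type L. By \eqref{blow}, $A_{n,j}f$ tends to the constant $w$ uniformly on compact subsets of $X_\Omega$.

In type C, $A_{n,j}f$ then has an attracting fixed point near $w$. In type I, let $\Delta\subset\Sigma_\Omega$ be a closed topological disc around $p(w)$. For large $n$ the set $A_{n,j}f(\Delta)$ misses $K$, and $p\circ A_{n,j}f$ maps $\Delta$ into itself. Brouwer's theorem gives a fixed point, which is a contact.

In type III, parametrize $\Sigma^*_\Omega$ by Euclidean centres as in Lemma \ref{flow}. For small $\delta>0$ put
$$\Delta=\{c:|c-w|\leq r(c)+\delta\}.$$
Since $r$ is $\kappa$-Lipschitz with $\kappa<1$, this is a closed topological disc in $\Omega$. For large $n$ and $x\in\Delta$, the disc $A_{n,j}f(x)$ lies within $\min(\delta,r(w)/2)$ of $w$. So the map $T$ associated with $A_{n,j}$ is defined on $\Delta$, with positive flow time. The disc $T(x)$ contains $A_{n,j}f(x)$, so $T(x)\in\Delta$. Again a fixed point exists and is a contact. In all three types we contradict $(*)$.

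\smallskip
\emph{Step 2.} Pass to a subsequence along which $(\lambda'/\lambda)^n\to1$. Then $A_{n,j}$ tends to the similarity $L_j(z)=a_jz+w_j$. Suppose that $\rho_\xi$ is not constant. For each $j$ there is then $x_j\in X$ with $|a_j|\rho_\xi(x_j)\neq1$. We claim that $w_j$ can be chosen so that $x_j$ is a contact of $L_j$ for the centres $\infty,\infty$.

In type C, choose $w_j$ so that $L_jf(x_j)=x_j$. In the other types, $x_j$ and $L_jf(x_j)$ have different heights. A ray of type I ends in $\C$, so it passes through every height smaller than that of its origin. A ray of type III passes through every larger height. Hence a suitable horizontal translation puts one of the two points on a ray issued from the other. This proves the claim.

By stability, $A_{n,j}$ has a contact near $x_j$ for each $j$ and all large $n$ in the subsequence. This contradicts $(*)$.
\end{proof}

\begin{proof}[Proof of Theorem C]
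Let $\Lambda_0$ be the set of repelling fixed points of $\Gamma$, which is dense in $\Lambda$. We first find $A\in PSL_2(\C)$ with $A=\phi$ on $\Lambda$ and $A=f$ on $X$. The first condition determines $A$, so type C can be treated separately from the other types.

On a component of type C, Lemma \ref{const} says that $f$ is a similarity in the coordinates attached to any $\xi\in\Lambda_0$. So it is a M\"obius map sending each such $\xi$ to $\phi(\xi)$, as required.

Let $X_1$ be the union of the components of types I and III, and suppose that it is nonempty. View points of $\HH$ and of $dS^3$ as unit vectors of $\R^{3,1}$, and choose a future null vector $v_\xi$ over each $\xi\in\Lambda_0$. When $\xi=\infty$, the inverse of the height of $x$ is a constant multiple of $-\langle x,v_\xi\rangle$, with the same constant for points and for discs. By Lemma \ref{const} there are future null vectors $v'_\xi$ over $\phi(\xi)$ such that
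\begin{equation}\label{pair}
\langle f(x),v'_\xi\rangle=\langle x,v_\xi\rangle\qquad(x\in X_1,\ \xi\in\Lambda_0).
\end{equation}
Let $x$ tend to $\eta\in\Lambda_0$ along an orbit. Then $x=t(v_\eta+o(1))$ and $f(x)=t'(v'_\eta+o(1))$ with $t,t'>0$. By \eqref{pair}, $t'/t$ tends to $\langle v_\eta,v_\xi\rangle/\langle v'_\eta,v'_\xi\rangle$ for every $\xi\neq\eta$. This ratio is therefore independent of $\xi$. Being symmetric, it is a constant $\omega^2$ with $\omega>0$.

The map $v_\xi\mapsto\omega v'_\xi$ preserves scalar products. The span $W$ of the $v_\xi$ and the span of the $v'_\xi$ are nondegenerate. So this map extends to an isometry $A$ of $\HH$, equal to $\phi$ on $\Lambda$. By \eqref{pair}, the orthogonal projection of $A^{-1}f(x)$ to $W$ is $\omega$ times that of $x$.

If $g$ is not Fuchsian, then $W=\R^{3,1}$. Comparing norms gives $\omega=1$, so $f=A$ on $X_1$. The isometry $A$ maps convex hull to convex hull. It therefore maps the component $\Omega$ faced by a surface to the component $\Omega'$ faced by its image. On the quotient of $\Omega$ it induces a map homotopic to the one induced by $\phi$, so $A$ preserves orientation.

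If $g$ is Fuchsian, then $\dim W=3$. We may choose $A$ orientation-preserving and normalize so that $A=\id$. Then $\phi$ preserves each of the two discs $\Omega$. A point of $X_\Omega$ can be written
$$\cosh t\;e+\sinh t\;\nu\quad\text{(type I)},\qquad \sinh t\;e+\cosh t\;\nu\quad\text{(type III)},$$
where $t\geq0$, $e$ lies in the invariant plane $\mathbb H^2$, and $\nu$ is its unit normal towards $\Omega$. The map $f$ preserves $e$ and multiplies its coefficient by $\omega$. Suppose that $\omega\neq1$; by symmetry we may assume that $\omega>1$. In type I, the surface $\Sigma'_\Omega$ is then disjoint from $K$. So $p\circ f$ descends to a strict contraction of $\Sigma_S$ homotopic to the identity, which is impossible. In type III, the de Sitter metric is $-dt^2+\sinh^2t\;g_{\mathbb H^2}$. At a maximum of $t$, the isometry $f$ would multiply lengths by $\omega$, which is also impossible. So $\omega=1$ and $f=A$ on $X_1$.

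Now $A$ induces an isometry $N_g\to N_{g'}$ which restricts to the $f_S$. It respects the marking of every component not of type L, so $b(g)$ and $b(g')$ agree on these components. They agree on $\partial_LM$ by hypothesis. In the non-Fuchsian case, Theorem \ref{bend} gives $g=g'$ in $\CC(M)$. In the Fuchsian case this holds because the holonomies are conjugate. There is thus an isometry $N_g\to N_{g'}$ isotopic to the identity. Its equivariant lift equals $\phi$ on $\Lambda$, so it is $A$.
\end{proof}

\section{The proof of Theorems A and B}

We fix an admissible $\mu$ and deform the remaining data. Call admissible data \emph{regular} if the metrics of type I are smooth with curvature $>-1$. Call a realization \emph{regular} if all its surfaces are strictly convex.

Let $h$ be a smooth metric on $S$ with curvature $K_h$. Equivariant, locally strictly convex isometric immersions of its universal cover into $\HH$ (type I) or $dS^3$ (type III) correspond, up to isometry, to positive $h$-self-adjoint operators $B$ with
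\begin{equation}\label{GC}
d^\nabla B=0,\qquad\det B=1+K_h\ \text{ (type I)},\qquad\det B=1-K_h\ \text{ (type III)}.
\end{equation}
In type III, the dual surface in $\HH$ has induced metric $h(B\cdot,B\cdot)$ and third fundamental form $h$.

\subsection{Limits of realizations}

\begin{lemma}\label{apriori}
Let $h_n$ be metrics on a component $S$ of type I or III, realized by strictly convex surfaces in manifolds $N_{g_n}$. If $h_n$ converges smoothly to a regular admissible metric $h$, then the operators $B_n$ are bounded in every $C^l$ norm.
\end{lemma}
\begin{proof}
Otherwise, after extraction, some derivative of $B_n$ blows up at points converging to a point $x$. Normalize the immersions $j_n$ of the universal cover so that their $1$-jets converge at a lift of $x$. No subsequence converges smoothly near that lift. In type I this contradicts Theorem \ref{imm}(1), applied on a small disc.

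In type III, Theorem \ref{imm}(2) gives a complete unit speed geodesic $c$ of $h$ such that $j_n\circ c$ subconverges to a spacelike geodesic of $dS^3$. Such a geodesic is $2\pi$-periodic. So the discs $j_nc(t)$ and $j_nc(t+2\pi)$ have the same limit. As they are not strictly nested, they are equal or their planes meet at an exterior angle $\theta_n\to0$.

We claim that their distance in the dual surface is at most $\theta_n$. Project the convex set $K_n$ orthogonally to a plane perpendicular to the intersection line of the two support planes. The image is a convex set inside a sector, touching both sides. By Gauss--Bonnet, the boundary arc facing the vertex turns by at most $\theta_n$. Its support lines are the traces of support planes of $K_n$. These form a path in the dual surface whose length is this turning, which proves the claim.

The dual surface is the cover of $(S,h_n)$ associated with the kernel of $\pi_1S\to\pi_1M$. So $c(t)$ and $c(t+2\pi)$ have the same image in this cover, for every $t$. We obtain a closed geodesic of $h$ of length $2\pi$ which is contractible in $M$, contrary to admissibility.
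\end{proof}

\begin{lemma}\label{closed}
Consider a sequence of data with lamination $\mu$, each having a regular realization. Suppose that it converges to admissible data: in Teichm\"uller space in type C, uniformly as distance functions in type I, and smoothly in type III. Then the limit has a realization. If a metric of type I converges smoothly to a metric of curvature $>-1$, the corresponding surface is strictly convex.
\end{lemma}
\begin{proof}
In type III, Lemma \ref{apriori} and \eqref{GC} show that the induced metrics of the surfaces subconverge smoothly. So, in both types I and III, the surfaces have bounded diameter, and each homotopy class of loops has representatives of bounded length. Projecting, we get the same length bounds on the corresponding components of $\partial C(g_n)$.

In type C, the nearest point projection from $\Omega$, with its Poincar\'e metric, to the boundary of the convex hull is Lipschitz. The constant depends only on a lower bound for the injectivity radius of $\Omega$ \cite{BC}. So lengths are bounded in this type too. Lemma \ref{closing} now applies, and we may assume that $g_n\to g\in Y_\mu$.

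Through each point of the surfaces passes a loop of bounded length which is nontrivial in $M$. Translation lengths are bounded below, so the surfaces stay within a bounded distance of the convex cores. Normalize the holonomies to converge. The convex sets bounded by the lifted surfaces then subconverge, and their limits define convex surfaces $\Sigma_S\subset N_g$ facing the same components.

The limit sets have nonempty interior, so the boundaries converge locally as radial graphs. By Alexandrov's convergence theorem \cite{Ale} (compare \cite{Slu}), the induced metrics converge uniformly under homeomorphisms which respect the markings. In type I we thus obtain maps from the prescribed limit metric onto $\Sigma_S$, in the homotopy class of the marking, whose distortion tends to $0$. A subsequence converges uniformly to an isometry in that class. Wherever the metrics converge smoothly to a regular metric, Lemma \ref{apriori} shows that the surfaces converge smoothly. The limit is then strictly convex and has the required first or third fundamental form.
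\end{proof}

\subsection{Deforming a realization}

\begin{lemma}\label{open}
Along a smooth path of regular data with lamination $\mu$, the set of parameters $s$ for which there is a regular realization is open.
\end{lemma}
\begin{proof}
Suppose that the data for $s=0$ have a regular realization with metric $g_0$. Let $S$ have type I or III, with metrics $h_s$ and operator $B_0$. We use the elliptic framework of \cite{Lab1,Lab3}.

Consider operators of class $C^{1,\alpha}$ satisfying the determinant condition in \eqref{GC}. Their variations at $B_0$, for fixed $h$, satisfy $\operatorname{tr}(B_0^{-1}\dot B)=0$. So $h(\dot B\cdot,\cdot)$ is the real part of a section of the square of the canonical bundle, for the conformal structure of $h(B_0\cdot,\cdot)$. On these sections $d^\nabla$ is a Cauchy--Riemann operator plus a term of order zero. Its index is $m_S$ by Riemann--Roch. It is surjective by the similarity principle \cite{Vek}, since its adjoint is an operator of the same kind on a line bundle of negative degree.

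Let $V_S$ be a finite-dimensional space of smooth symmetric $2$-tensors. By the implicit function theorem, the triples $(s,v,B)$ near $(0,0,B_0)$, with $v\in V_S$ and with $B$ solving \eqref{GC} for $h_s+v$, form a manifold $\mathcal X_S$ of dimension $1+\dim V_S+m_S$. The function $s$ is a submersion on it, and each $B$ is smooth by elliptic regularity.

Holonomy is a smooth map from $\mathcal X_S$ to the $PSL_2(\C)$-character variety of $\pi_1S$. Near the point considered, this variety is a manifold of dimension $2m_S$. Every tangent vector to it comes from a smooth family of equivariant immersions, and hence from a solution $(\dot h,\dot B)$ of the linearization of \eqref{GC}. Choose $V_S$ to contain the tensors $\dot h$ obtained from a basis. Then $(s,\mathrm{hol})$ is a submersion. So $\mathcal X_S$ has local coordinates $(s,\mathrm{hol},w_S)$, with $w_S\in\R^{\dim V_S-m_S}$.

Given small $s$ and $w_S$, and $g\in Y_\mu$ near $g_0$, restrict the holonomy of $g$ to $\pi_1S$. We obtain a point $(s,v_S,B)$ of $\mathcal X_S$. The corresponding equivariant surface in $\HH$ is close to the original one. By the Ehresmann--Thurston principle \cite[Section I.1.7]{CEM}, it descends to an embedded, locally strictly convex surface in $N_g$ parallel to $S$. Its inner side has locally convex boundary and is a deformation retract of $N_g$, so it is geodesically convex. We thus have a strictly convex surface facing $S$ and realizing $h_s+v_S$.

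For $S$ of type C, let $v_S\in\R^{m_S}$ be the difference, in a chart of Teichm\"uller space, between the conformal structure of $g$ and the one prescribed at time $s$. Define
$$F_s\big(g,(w_S)\big)=(v_S)_{S\not\subset\partial_LM}.$$
This is a continuous family of maps between manifolds of the same dimension, by \eqref{dim}. The map $F_0$ vanishes at the base point.

It is also injective. Two points with the same image give two realizations of the same data, with surfaces parametrized isometrically by $S$. By Theorem C they have the same $g$ and the same operators $B$, hence the same $w_S$. So $F_0$ has local degree $\pm1$, and $F_s$ has a zero for all small $s$. This zero is a regular realization.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem A]
Admissibility is necessary. For $\mu$ this is Theorem \ref{bend}, and in type I it is Alexandrov's theorem on convex surfaces \cite{Ale}. In type III it is part of \cite[Theorem 0.2]{Sch2}, applied after cutting the other ends along $k$-surfaces. Uniqueness is Theorem C.

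For existence, first suppose that the data are regular. Choose $g_0\in Y_\mu$. Its conformal structures at infinity and its $k$-surfaces give regular data with a regular realization. We join these to the given data by a piecewise smooth path of regular data. In type C any path will do. In types I and III, multiply the initial metric by a factor increasing from $1$ to a large $t$, interpolate linearly to $t$ times the final metric, and scale back down. Scaling up preserves regularity and admissibility. For large $t$, the metrics of the middle segment have small curvature and large injectivity radius, so they too are regular and admissible. By Lemmas \ref{closed} and \ref{open}, all the data on this path have regular realizations.

In general, a metric of curvature $\geq-1$ on a closed surface is a uniform limit of smooth metrics of curvature $>-1$ \cite[Lemmas 1.13 and 1.14]{Slu}. Approximate in this way each metric of type I which is not regular, and keep all the other data fixed. Lemma \ref{closed} gives a realization, in which the regular metrics are carried by strictly convex surfaces.
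\end{proof}

\begin{proof}[Proof of Theorem B]
No essential annulus of $S\times[0,1]$ has its boundary in $S\times\{1\}$, so $\mu$ is admissible by Lemma \ref{explicit}. A closed curve of $S\times\{0\}$ is contractible in $S\times[0,1]$ exactly when it is contractible in $S$. The data are therefore admissible, and Theorem A applies.
\end{proof}

\begin{thebibliography}{BDMS}
\bibitem[Ale]{Ale} A. D. Alexandrov, \emph{Selected works, Part II: Intrinsic geometry of convex surfaces}, Chapman \& Hall/CRC, 2006.
\bibitem[AIM]{AIM} K. Astala, T. Iwaniec, G. Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton Univ. Press, 2009.
\bibitem[BBZ]{BBZ} T. Barbot, F. B\'eguin, A. Zeghib, Prescribing Gauss curvature of surfaces in 3-dimensional spacetimes, application to the Minkowski problem in the Minkowski space, \emph{Ann. Inst. Fourier} 61 (2011).
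\bibitem[Bel]{Bel} M. Belraouti, Sur la g\'eom\'etrie de la singularit\'e initiale des espaces-temps plats globalement hyperboliques, \emph{Ann. Inst. Fourier} 64 (2014).
\bibitem[BO]{BO} F. Bonahon, J.-P. Otal, Laminations mesur\'ees de plissage des vari\'et\'es hyperboliques de dimension 3, \emph{Ann. of Math.} 160 (2004).
\bibitem[BDMS]{BDMS} F. Bonsante, J. Danciger, S. Maloni, J.-M. Schlenker, The induced metric on the boundary of the convex hull of a quasicircle in hyperbolic and anti-de Sitter geometry, \emph{Geom. Topol.} 25 (2021).
\bibitem[BC]{BC} M. Bridgeman, R. Canary, The Thurston metric on hyperbolic domains and boundaries of convex hulls, \emph{Geom. Funct. Anal.} 20 (2010).
\bibitem[CEM]{CEM} R. Canary, D. Epstein, A. Marden (eds.), \emph{Fundamentals of hyperbolic geometry: selected expositions}, Cambridge Univ. Press, 2006.
\bibitem[CS]{CS} Q. Chen, J.-M. Schlenker, The geometric data on the boundary of convex subsets of hyperbolic manifolds, arXiv:2210.11782.
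\bibitem[Dul]{Dul} B. Dular, Bending parameterization of geometrically finite hyperbolic manifolds, arXiv:2609.29450.
\bibitem[DS1]{DS1} B. Dular, J.-M. Schlenker, Convex co-compact hyperbolic manifolds are determined by their pleating lamination, arXiv:2403.10090.
\bibitem[DS2]{DS2} B. Dular, J.-M. Schlenker, Convex co-compact hyperbolic manifolds are determined by the induced metric on the boundary of their convex core, arXiv:2612.00396.
\bibitem[GD]{GD} A. Granas, J. Dugundji, \emph{Fixed point theory}, Springer, 2003.
\bibitem[HS]{HS} Z.-X. He, O. Schramm, Fixed points, Koebe uniformization and circle packings, \emph{Ann. of Math.} 137 (1993).
\bibitem[KS]{KS} L. Keen, C. Series, Continuity of convex hull boundaries, \emph{Pacific J. Math.} 168 (1995).
\bibitem[Lab1]{Lab1} F. Labourie, Immersions isom\'etriques elliptiques et courbes pseudo-holomorphes, \emph{J. Differential Geom.} 30 (1989).
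\bibitem[Lab2]{Lab2} F. Labourie, Probl\`eme de Minkowski et surfaces \`a courbure constante dans les vari\'et\'es hyperboliques, \emph{Bull. Soc. Math. France} 119 (1991).
\bibitem[Lab3]{Lab3} F. Labourie, M\'etriques prescrites sur le bord des vari\'et\'es hyperboliques de dimension 3, \emph{J. Differential Geom.} 35 (1992).
\bibitem[Lec]{Lec} C. Lecuire, Plissage des vari\'et\'es hyperboliques de dimension 3, \emph{Invent. Math.} 164 (2006).
\bibitem[Mar]{Mar} A. Marden, The geometry of finitely generated Kleinian groups, \emph{Ann. of Math.} 99 (1974).
\bibitem[Mes]{Mes} A. Mesbah, The induced metric and bending lamination on the boundary of convex hyperbolic 3-manifolds, arXiv:2306.08521.
\bibitem[Pro1]{Pro1} R. Prosanov, Rigidity of compact Fuchsian manifolds with convex boundary, \emph{Int. Math. Res. Not.} (2023).
\bibitem[Pro2]{Pro2} R. Prosanov, Hyperbolic 3-manifolds with boundary of polyhedral type, arXiv:2210.17271.
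\bibitem[Sch1]{Sch1} J.-M. Schlenker, Surfaces convexes dans des espaces lorentziens \`a courbure constante, \emph{Comm. Anal. Geom.} 4 (1996).
\bibitem[Sch2]{Sch2} J.-M. Schlenker, Hyperbolic manifolds with convex boundary, \emph{Invent. Math.} 163 (2006).
\bibitem[Slu]{Slu} D. Slutskiy, Compact domains with prescribed convex boundary metrics in quasi-Fuchsian manifolds, \emph{Bull. Soc. Math. France} 146 (2018); numbering as in arXiv:1405.1650.
\bibitem[Vek]{Vek} I. N. Vekua, \emph{Generalized analytic functions}, Pergamon Press, 1962.
\bibitem[Vic]{Vic} J. W. Vick, \emph{Homology theory}, 2nd ed., Springer, 1994.
\end{thebibliography}

\end{document}
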